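# Periodic diffeomorphisms of every odd order on $K3\,\#\,(S^2\times S^2)$ and on homotopy $K3$ surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $n$ we construct a symplectic homotopy $K3$ surface $X_n$ with an effective symplectic $\mathbb Z_n$-action that is trivial on homology. We prove that $X_n\#(S^2\times S^2)$ is diffeomorphic to $K3\#(S^2\times S^2)$. So this one simply connected smooth manifold, which has no smooth circle action, has periodic diffeomorphisms of every odd order. This answers W. Chen's boundedness question in the negative.

## 1. Introduction

Actions are effective, and $K3$ denotes the standard smooth $K3$ surface. A *homotopy $K3$ surface* is a smooth manifold homeomorphic to it. We identify $\mathbb Z_n$ with the group of $n$th roots of unity.

A finite group acting on a closed oriented surface of genus at least two has bounded order and acts faithfully on homology. The following questions ask for analogues in dimension four; see the survey [C2].

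**Boundedness** (Chen [C1, Main Question]). Suppose that a smooth 4-manifold has no smooth circle action. Is there a constant $C$ such that it has no smooth $\mathbb Z_p$-action for any prime $p>C$?

**Homological rigidity.** Can a finite group act smoothly and homologically trivially on a homotopy $K3$ surface? For the standard smooth structure this is Edmonds's question [Kir, Problem 4.124].

Spin manifolds of nonzero signature are the natural test for the first question. By Atiyah and Hirzebruch [AH], a closed connected spin manifold with $\hat A\neq0$ has no smooth circle action.

### Previous results

* Edmonds [E] constructed homologically trivial *locally linear* $\mathbb Z_p$-actions on every closed simply connected 4-manifold, for all primes $p>3$. Kiyono [Kiy] showed that on a spin manifold other than $S^4$ or $S^2\times S^2$, and for all large $p$, some such actions are not smooth in any smooth structure.
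* Chen [C1] proved bounds on $p$ for holomorphic and for symplectic actions. In high dimensions, aspherical manifolds of Cappell, Weinberger and Yan [CWY] have arbitrarily large cyclic symmetry and no circle action; see [Mu, §3]. I know of no earlier example in dimension four.
* Matumoto [Ma] and Ruberman [R] excluded homologically trivial involutions of $K3$. Ruberman's theorem covers all closed simply connected spin 4-manifolds of nonzero signature. Chen and Kwasik [CK] excluded homologically trivial finite group actions on the standard $K3$ that preserve a symplectic form.
* Catanese, Liu and Schütt [CLS] found properly elliptic surfaces with $p_g>0$ and automorphisms acting trivially on rational cohomology. For $p_g=1$ they obtain the orders $2,3,5$, and their bounds exclude primes above $7$. Their surfaces need not be simply connected. Their method does appear to give a homotopy $K3$ surface for order $3$, so I claim no priority for bare existence in that order.

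### New results

**Theorem A.** *For every odd $n\ge3$ there is a symplectic homotopy $K3$ surface $X_n$ with a homologically trivial symplectic $\mathbb Z_n$-action. The fixed set consists of four spheres and sixteen points, and the action is free elsewhere. Moreover, there is a diffeomorphism*
$$X_n\#(S^2\times S^2)\cong K3\#(S^2\times S^2).$$

**Theorem B.** *Let $a,b\geq1$. The manifold $aK3\,\#\,b(S^2\times S^2)$, with its standard smooth structure, has a smooth homologically trivial $\mathbb Z_n$-action if and only if $n$ is odd. It has no smooth circle action. Hence Chen's question has a negative answer, even for simply connected manifolds.*

The first part of the next corollary is a smooth, stable form of Edmonds's theorem. The second shows that the Atiyah–Hirzebruch theorem has no analogue for large cyclic groups in any dimension $4m$.

**Corollary C.**

1. *For every closed simply connected smooth 4-manifold $M$ there is a $k$ such that $M\#k(S^2\times S^2)$ has a smooth homologically trivial $\mathbb Z_n$-action for every odd $n$.*
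2. *For every $m\ge1$ there is a closed simply connected spin $4m$-manifold with $\hat A=2^m$ on which $(\mathbb Z_n)^m$ acts smoothly for every odd $n$.*

By [CK], the manifolds $X_n$ are not diffeomorphic to $K3$. Edmonds's question for the standard smooth structure is not settled here. The case $n=3$ of Theorem A contradicts Theorem 1.1 of the preprint [Kim]; see Remark 6.1.

### Method

Our construction resembles Kiyono's scheme. He takes fixed point data from linear models and reassembles them on a spin manifold $X$. If the resulting homologically trivial action is smooth, the orbifold $10/8$ inequality of Fukumoto and Furuta [FF] gives
$$-b_2^-(X)<\dim(\operatorname{ind}_{\mathbb Z_n}D)^{\mathbb Z_n}<b_2^+(X), \tag{1}$$
where $D$ is the Dirac operator. The middle term is a sum of contributions from the models. Kiyono chooses models that make it grow linearly with the order of the group.

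We use a block of nonzero signature whose contribution stays bounded. Half of a rational elliptic surface with a circle action has this property: its signature is $-4$ and it contributes $\pm\frac12$ for every odd $n$. Four such blocks have the Euler characteristic and signature of $K3$ and satisfy (1).

We then assemble the four blocks smoothly, joining them by a mapping torus whose cyclic covers provide the actions. The existence proof does not depend on the index computation. To identify the stabilized manifolds we use the round handle argument of Baykur and Sunukjian [BS].

## 2. The block

Let $T=\mathbb C/(\mathbb Z+i\mathbb Z)$, with coordinate $w=u+iv$. Let $\Delta\subset\mathbb C$ be a closed disc about $0$, with coordinate $z$. Define $N$ to be the minimal resolution of
$$(\Delta\times T)/\pm1,\qquad (z,w)\sim(-z,-w).$$

The manifold $N$ retracts onto a tree of five $(-2)$-spheres, which is a Kodaira fibre of type $I_0^*$. The tree consists of the four exceptional curves and the *central sphere*, the proper transform of $\{z=0\}$. Hence
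$$\pi_1(N)=1,\qquad \chi(N)=6,\qquad \sigma(N)=-4.$$
The form $dz\wedge dw$ extends to a nowhere zero holomorphic 2-form, so $N$ is spin.

The circle action $\zeta\cdot(z,w)=(\zeta z,w)$ lifts to $N$. It preserves a Kähler form that is flat away from small neighbourhoods of the exceptional curves. To obtain this form, use at each singular point the usual $U(2)$-invariant Kähler form on the resolution of $\mathbb C^2/\pm1$ that is flat outside a small compact set.

**Lemma 2.1.** *Let $\zeta\ne1$ have odd order. Its fixed set in $N$ consists of the central sphere, with normal eigenvalue $\zeta$, and four points with eigenvalues $(\zeta^{-1},\zeta^2)$.*

*Proof.* A point with $z\neq0$ is not fixed, because $\zeta z\ne\pm z$. The central sphere is fixed pointwise. Centre $w$ at a point of order at most two. The corresponding exceptional curve is covered by the charts $(z/w,w^2)$ and $(w/z,z^2)$. In these charts $\zeta$ has eigenvalues $(\zeta,1)$ and $(\zeta^{-1},\zeta^2)$. ∎

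We now apply Kiyono's test to this block. Let $n$ be odd, and write $\zeta=h^2$ with $h\in\mathbb Z_n$. By the $G$-spin theorem [AH], for $h\neq1$ the fixed set in $N$ contributes
$$\frac{h+h^{-1}}{(h-h^{-1})^2}-\frac{4}{(h^2-h^{-2})(h-h^{-1})}
=\frac1{h+h^{-1}}=\frac12\sum_{j=0}^{n-1}(-1)^jh^{2j+1}\tag{2}$$
to the equivariant Dirac index. At $h=1$ the right side is $\frac12=-\sigma(N)/8$. Its average over $\mathbb Z_n$ is $\frac12(-1)^{(n-1)/2}$, which is bounded independently of $n$.

## 3. Closed 4-manifolds from 3-manifolds with Klein bottle boundary

Call a compact connected 3-manifold $E$ *admissible* if its boundary consists of four Klein bottles. Let $\widetilde E$ be its orientation double cover, with deck involution $\tau$. Put
$$V(E)=(\widetilde E\times\mathbb R/\mathbb Z)\big/\big((e,v)\sim(\tau e,-v)\big).$$
This is an orientable 4-manifold and a circle bundle over $E$. We identify $E$ with the section $\{v=0\}$.

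The same construction applied to the Klein bottle
$$K=(\partial\Delta\times\mathbb R/\mathbb Z)\big/\big((z,u)\sim(-z,-u)\big)$$
gives $\partial N$.

Orient $V(E)$ and identify each component of $\partial E$ with $K$. Each identification has two lifts to the orientation covers. Each lift identifies a component of $\partial V(E)$ with $\partial N$. Exactly one of the two makes the orientation of $V(E)$ fit the complex orientation of $N$. Using these lifts, define the closed oriented manifold
$$X(E)=V(E)\cup(N\sqcup N\sqcup N\sqcup N).$$

**Lemma 3.1.** *The oriented diffeomorphism type of $X(E)$ depends only on the diffeomorphism type of $E$. It has $\chi=24$ and $\sigma=-16$. It is simply connected if $\pi_1(E)$ is normally generated by loops in $\partial E$.*

*Proof.* The mapping class group of $K$ is $\mathbb Z_2\times\mathbb Z_2$ [L]. It is generated by the maps with orientation-preserving lifts
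$$(z,u)\mapsto(z,u+\tfrac12),\qquad (z,u)\mapsto(\bar z,-u).$$
The induced maps of $\partial N$ extend over $(\Delta\times T)/\pm1$ as $(z,w)\mapsto(z,w+\frac12)$ and $(z,w)\mapsto(\bar z,-\bar w)$. The first is holomorphic and the second is antiholomorphic, so both lift to $N$. Thus the boundary identifications do not matter.

The diffeomorphism $[e,v]\mapsto[\tau e,v]$ reverses the orientation of $V(E)$ and interchanges the two lifts of each identification. So the orientation chosen on $V(E)$ does not matter either. It also follows that $\sigma(V(E))=0$. Since $\chi(V(E))=0$, additivity gives $\chi=24$ and $\sigma=-16$.

Finally, $N$ is simply connected. So $\pi_1X(E)$ is the quotient of $\pi_1V(E)$ by the normal closure of the loops in $\partial V(E)$. These loops include the circle fibre and all loops in $\partial E$. ∎

### Spin structures on circles

A normally framed circle $c$ in a spin 4-manifold inherits a spin structure. Put $q(c)=0\in\mathbb Z/2$ if this is the bounding structure, and $q(c)=1$ otherwise. Thus $q(c)=1$ exactly when the loop of frames, consisting of the tangent vector and the normal framing, lifts to a closed loop in the spin bundle.

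Suppose that $X(E)$ is spin. An orientable two-sided surface $F\subset E$ is normally framed in $X(E)$ by its normal in $E$ and by $\partial_v$. So $F$ inherits a spin structure, and $q$ is defined on simple closed curves in $F$. We use two standard facts [J].

* **(S1)** If $F$ is compact, the sum of $q$ over its boundary circles is zero.
* **(S2)** If $F$ is a torus, the value of $q$ on an essential simple curve depends only on its mod 2 homology class, and $q(\alpha+\beta)=q(\alpha)+q(\beta)+\alpha\cdot\beta$.

On $N$, and on a Kummer surface, the unique spin structure comes from the $SU(2)$-structure defined by $dz\wedge dw$. This gives a third fact.

* **(S3)** Take a closed straight line in $\Delta\times T$, or in the 4-torus, that is disjoint from its image under $-1$. Give it a constant normal framing. Its image in $N$, or in the Kummer surface, has $q=1$.

### Surgery and stabilization

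Write $X\sim X'$ if $X\#(S^2\times S^2)\cong X'\#(S^2\times S^2)$. This is an equivalence relation.

Let $\gamma$ be an orientation-preserving knot in the interior of $E$, with solid torus neighbourhood $\nu$ and meridian $\mu$. A Dehn surgery on $\gamma$ with slope $\mu'$ is *integral* if $\mu\cdot\mu'=\pm1$.

**Lemma 3.2** (compare [BS]). *Let $E'$ be obtained from $E$ by an integral surgery with slope $\mu'$. Suppose that $X(E)$ and $X(E')$ are simply connected, that $X(E)$ is spin, and that $q(\mu')=0$ on $\partial\nu$. Then $X(E')$ has a spin structure agreeing with that of $X(E)$ outside the surgery region, and $X(E)\sim X(E')$.*

*Proof.* The part of $V(E)$ over $\nu$ is $\nu\times S^1$. Attach $D^2\times D^2\times S^1$ to $X(E)\times[0,1]$ along
$$\partial D^2\times D^2\times S^1=\nu\times S^1\times\{1\},$$
using the framing $\mu'$ of $\gamma$. The result is a cobordism from $X(E)$ to $X(E')$.

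Cutting $S^1$ into two arcs decomposes the attached piece into a 5-dimensional 2-handle followed by a 3-handle. The framed attaching circle of the 2-handle is isotopic to $\mu'$ with the framing used to define $q$. Since $q(\mu')=0$, the spin structure extends over the 2-handle. It always extends over a 3-handle. So the cobordism is spin, which proves the first assertion.

Let $Y$ be the level between the two handles. It is obtained from $X(E)$ by surgery on a circle. Reading the cobordism backwards, it is also obtained from $X(E')$ by surgery on a circle. In a simply connected 4-manifold, such a surgery gives the connected sum with an $S^2$-bundle over $S^2$ [GS, §5.2]. Since $Y$ is spin, both bundles are trivial. Hence
$$X(E)\#(S^2\times S^2)\cong Y\cong X(E')\#(S^2\times S^2).\qquad∎$$

## 4. Mapping tori of the four-holed sphere

Let $P$ be the sphere with four open discs removed. Let $\Gamma$ be the group of isotopy classes of diffeomorphisms of $P$ that map each boundary circle to itself. Isotopies need not fix the boundary pointwise. If $f\in\Gamma$ reverses orientation, its mapping torus $E_f$ is admissible.

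Call a simple closed curve $d\subset P$ *essential* if it cuts $P$ into two pairs of pants. Regard such a curve as a knot in a fibre of $E_f$. Let $\mu$ be its meridian and $\lambda$ its parallel in the fibre. Write $E_f(d)$ for the result of surgery with slope $\lambda$.

**Lemma 4.1.** *The manifolds $X(E_f)$ and $X(E_f(d))$ are simply connected.*

*Proof.* We use Lemma 3.1. The group $\pi_1P$ is generated by boundary loops. The remaining generator of $\pi_1E_f$ can be taken in a boundary Klein bottle. This proves the first case.

For the second case, cut $E_f$ along the fibre containing $d$, and attach a 3-dimensional 2-handle along each of the two copies of $d$. Call the result $Z$. Each end of $P\times[0,1]$ has become two annuli, and $E_f(d)$ is obtained from $Z$ by identifying these four annuli in pairs.

The group $\pi_1Z$ is a quotient of $\pi_1P$, so it is killed by boundary loops. The quotient of $\pi_1E_f(d)$ by the normal closure of $\pi_1Z$ is free on two generators, one for each identified annulus. Each annulus meets a boundary Klein bottle that is disjoint from the other annulus. That Klein bottle contains a loop crossing the given annulus exactly once. So boundary loops kill both generators. ∎

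**Lemma 4.2.** *Let $f\in\Gamma$ reverse orientation, and suppose that $X(E_f)$ is spin. Let $t$ be the Dehn twist about an essential curve $d$, and put $g=t^{\pm2}f$. Then $X(E_g)$ is spin and $X(E_g)\sim X(E_f)$.*

*Proof.* Each boundary circle of a fibre is a two-sided nonseparating curve in a Klein bottle. Such a curve is isotopic to the circle $\{z=\text{const}\}$ in $K$ [L]. The spin structure of $X(E_f)$ restricts to the unique one on each copy of $N$. So (S3) gives $q=1$ on all four boundary circles.

Applying (S1) to a pair of pants bounded by $d$ gives $q(\lambda)=1+1=0$. Applying it to a meridian disc gives $q(\mu)=0$. By (S2), $q(\mu\pm2\lambda)=0$.

Surgery on $d$ with slope $\mu+k\lambda$ composes the monodromy with $t^{k}$, up to a sign convention for $k$. So $E_g$ is the surgery with one of the slopes $\mu\pm2\lambda$. Change the filling of the exterior of $d$ in two steps:
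$$\mu\ \longrightarrow\ \lambda\ \longrightarrow\ \mu\pm2\lambda .$$
The three fillings are $E_f$, $E_f(d)$ and $E_g$. Consecutive slopes meet once, and all three slopes have $q=0$. The three associated 4-manifolds are simply connected by Lemma 4.1. Now apply Lemma 3.2 twice. ∎

**Proposition 4.3.** *Let $f\in\Gamma$ reverse orientation, and suppose that $X(E_f)$ is spin. Then for every odd $n$ the manifold $X(E_{f^n})$ is spin, and $X(E_{f^n})\sim X(E_f)$.*

*Proof.* View $P$ as the double of a square with its corners cut off, doubled along what remains of the four sides. Let $r$ exchange the two halves. Let $a$ and $b$ be the Dehn twists about the doubles of the two midlines.

The orientation-preserving subgroup of $\Gamma$ is the pure mapping class group of the four-punctured sphere. It is generated by $a$ and $b$. By the lantern relation, $(ab)^{-1}$ is also a Dehn twist about an essential curve [FM, §§4.2, 5.1]. The reflection $r$ preserves both doubled midlines, so $rar^{-1}=a^{-1}$ and $rbr^{-1}=b^{-1}$.

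Let $H$ be the subgroup generated by the squares of all Dehn twists about essential curves. It is normal in $\Gamma$. The quotient $\Gamma/H$ is generated by $a,b,r$, and in it
$$a^2=b^2=r^2=(ab)^2=(ra)^2=(rb)^2=1.$$
So $\Gamma/H$ is an elementary abelian 2-group. Hence $f^2\in H$, and $f^n\in Hf$ for odd $n$. Apply Lemma 4.2 repeatedly. ∎

## 5. Two surgeries on the Kummer surface

It remains to find one $f$ for which $X(E_f)$ is spin and $X(E_f)\sim K3$.

Let $T'=\mathbb R^2/\mathbb Z^2$, with coordinates $(x,y)$. Remove small open round discs about the four points of order at most two, and call the result $T'_\circ$. Put
$$E_0=(T'_\circ\times\mathbb R/\mathbb Z)\big/\big((x,y,u)\sim(-x,-y,-u)\big).$$
Then $E_0$ is admissible and $V(E_0)=(T'_\circ\times T)/\pm1$. The manifold $X(E_0)$ is the Kummer surface of $T'\times T$, so $X(E_0)\cong K3$.

Let $\gamma_1,\gamma_2\subset E_0$ be the images of the circles
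$$\{y=\tfrac14,\ u=0\},\qquad \{x=\tfrac14,\ u=\tfrac12\}.$$
They are disjoint orientation-preserving knots. On the boundary of a thin round tube about $\gamma_j$, let $\mu_j$ be the meridian and $\ell_j$ a straight parallel of $\gamma_j$. Define $E_1$ by surgery on both knots, with slopes $\mu_j+\ell_j$. Let $E'$ be the result of the surgery on $\gamma_1$ alone.

**Proposition 5.1.** *There are an orientation-reversing $f\in\Gamma$ and an essential curve $d$ such that $E_1\cong E_f$ and $E'\cong E_f(d)$.*

*Proof.* **Step 1: cutting $E_0$ in two.** The manifold $E_0$ is a circle bundle over $T'_\circ/\pm1$. Cut the base along the four arcs $x=0$, $x=\frac12$, $y=0$ and $y=\frac12$. It falls into two pieces $O_+$ and $O_-$. These are the squares $[0,\frac12]\times[0,\frac12]$ and $[0,\frac12]\times[-\frac12,0]$ with their corners cut off.

Accordingly, $E_0$ falls into two solid tori $O_\pm\times\mathbb R/\mathbb Z$. The boundary of each consists of eight annuli:

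* two *$x$-annuli*, on which $x$ is constant;
* two *$y$-annuli*, on which $y$ is constant;
* four *corner annuli*, which lie in $\partial E_0$.

In each solid torus, $\gamma_1$ is a midline of the disc $\{u=0\}$, joining the two $x$-annuli. Likewise $\gamma_2$ is a midline of the disc $\{u=\frac12\}$, joining the two $y$-annuli.

Remove the open tubes about these two arcs and call the result $C_\pm$. Let $A_j^\pm\subset\partial C_\pm$ be the annular wall of the tube about $\gamma_j$. Let $P_1^\pm$ be the union of $A_1^\pm$ and the two punctured $x$-annuli. Define $P_2^\pm$ in the same way from $A_2^\pm$ and the $y$-annuli. Each $P_j^\pm$ is a four-holed sphere in which the core of $A_j^\pm$ is essential.

**Step 2: $C_\pm$ is a product $P\times[0,1]$ with ends $P_1^\pm$ and $P_2^\pm$.** We drop the sign. The tubes cut each of the discs $\{u=0\}$ and $\{u=\frac12\}$ into two pieces. Each of these four pieces is a rectangle with one side on $P_1$, the opposite side on $P_2$, and the other two sides crossing corner annuli.

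The four rectangles cut $C$ into two balls, given by $0\le u\le\frac12$ and $\frac12\le u\le1$. Each ball meets $P_1$ in a single disc, made of two half-annuli joined by half of $A_1$. In the same way it meets $P_2$ in a single disc. The rest of its boundary is an annulus made of the four rectangles and four halves of corner annuli, each running from $P_1$ to $P_2$.

Choose compatible product structures on the rectangles and the corner annuli. They extend to a product structure $D^2\times[0,1]$ on each ball. Regluing the two balls proves the claim.

**Step 3: filling.** The exterior of $\gamma_1\cup\gamma_2$ is obtained from $C_+\sqcup C_-$ by gluing $P_j^+\setminus\operatorname{int}A_j^+$ to $P_j^-\setminus\operatorname{int}A_j^-$ for $j=1,2$. The torus around $\gamma_j$ is $A_j^+\cup A_j^-$, and both annuli have core $\mu_j$.

The surgery is integral, so $\mu_j$ is a longitude of the new solid torus. That solid torus is therefore a product region between $A_j^+$ and $A_j^-$. Inserting it has the same effect as extending the gluing to a diffeomorphism $P_j^+\to P_j^-$.

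Thus $E_1$ consists of two copies of $P\times[0,1]$ glued along both ends, so it is a $P$-bundle over the circle. Its boundary consists of four Klein bottles. Hence the monodromy $f$ preserves each boundary circle and reverses orientation.

The core of the second new solid torus is an essential curve $d$ in a fibre, and its parallel in the fibre is $\mu_2$. Surgery on $d$ with that slope undoes the surgery on $\gamma_2$. So $E'\cong E_f(d)$. ∎

Fix this $f$ from now on.

**Proposition 5.2.** *The manifold $X(E_1)$ is spin, and $X(E_1)\sim K3$. The manifold $V(E_1)$ has a symplectic form equal to $dx\wedge dy+du\wedge dv$ near its boundary.*

*Proof.* In the Kummer surface, $q(\mu_j)=0$ by (S1) and $q(\ell_j)=1$ by (S3). By (S2),
$$q(\mu_j+\ell_j)=0+1+1=0.$$
The manifolds $X(E')$ and $X(E_1)$ are simply connected by Proposition 5.1 and Lemma 4.1. Apply Lemma 3.2 to the two surgeries $E_0\to E'\to E_1$. This proves the first assertion.

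Give $V(E_0)$ the symplectic form $dx\wedge dy+du\wedge dv$. The tori over $\gamma_1$ and $\gamma_2$ are disjoint. They have coordinates $(x,v)$ and $(y,v)$ respectively, so they are Lagrangian. Their parallel translates are also Lagrangian, so $\ell_j$ is a Lagrangian push-off of $\gamma_j$.

The torus surgery with new meridian $\mu_j+\ell_j$ is therefore a Luttinger surgery. Its result has a symplectic form that is unchanged outside a small neighbourhood of the torus [ADK]. These two surgeries turn $V(E_0)$ into $V(E_1)$. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Let $n$ be odd. Let $E_n\to E_1$ be the $n$-fold cyclic cover pulled back from the base circle of the fibration, so that $E_n\cong E_{f^n}$. Put
$$X_n=X(E_n).$$

**The manifold.** By Lemmas 3.1 and 4.1, $X_n$ is simply connected, with $\chi=24$ and $\sigma=-16$. By Propositions 4.3 and 5.2 it is spin, and
$$X_n\sim X(E_1)\sim K3.$$
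By Freedman's classification [Fr], it is homeomorphic to $K3$.

**The action.** The induced map $V(E_n)\to V(E_1)$ is a regular $\mathbb Z_n$-cover. Pull back the symplectic form of Proposition 5.2. The deck group then acts freely and symplectically on $V(E_n)$. We extend this action over the four blocks.

A collar of a boundary component of $V(E_1)$ has the form $(A\times T)/\pm1$ with its flat symplectic form, where $A$ is a round annulus in the $z$-plane. The fibration of $E_1$ induces a surjection $\pi_1K\to\mathbb Z$. Since $H^1(K;\mathbb Z)\cong\mathbb Z$, this surjection is, up to sign, the one induced by $[z,u]\mapsto z^2/|z|^2$. Over the collar, the cover is therefore
$$(\sqrt n\,A\times T)/\pm1\longrightarrow(A\times T)/\pm1,\qquad
(\rho e^{i\theta},w)\longmapsto\Big(\frac{\rho}{\sqrt n}\,e^{in\theta},\,w\Big).$$

This map is well defined because $n$ is odd. It pulls the flat symplectic form back to the flat symplectic form. Its deck transformations are the maps $(z,w)\mapsto(\zeta z,w)$ with $\zeta\in\mathbb Z_n$.

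Thus, on each collar of $V(E_n)$, an element $\zeta$ of the deck group acts by multiplying $z$ by $\zeta^{\pm1}$. Use these collars to attach the four copies of $N$, with $\Delta$ of the appropriate radius. By Lemma 3.1 the result is $X_n$. By Section 2, the symplectic form and the action both extend over each block.

**Homology.** By Lemma 2.1, every $g\neq1$ in $\mathbb Z_n$ has the same fixed set, consisting of four spheres and sixteen points. The Lefschetz formula gives
$$2+\operatorname{tr}\big(g_*\mid H_2(X_n)\big)=4\cdot2+16=24.$$
Now $H_2(X_n)\cong\mathbb Z^{22}$, and a $22\times22$ matrix of finite order with trace $22$ is the identity. So the action is homologically trivial. ∎

### Proof of Theorem B

Let $n\ge3$ be odd. At a point of a fixed sphere of $X_n$, the real tangent representation is $\mathbb R^2\oplus\mathbb C$. The action is trivial on $\mathbb R^2$ and standard on $\mathbb C$. The same representation occurs on $S^2\times S^2$ when $\mathbb Z_n$ rotates one factor.

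This representation has an orientation-reversing equivariant isometry, given by a reflection of $\mathbb R^2$. So we can form equivariant connected sums at such points. The sums are homologically trivial and still contain fixed spheres of the same kind.

We obtain a homologically trivial action on $aX_n\#b(S^2\times S^2)$. Since $b\geq1$, applying Theorem A to one summand $X_n$ at a time gives
$$aX_n\#b(S^2\times S^2)\cong aK3\#b(S^2\times S^2).$$

This manifold is simply connected and spin, with signature $-16a\neq0$. By [R] it has no homologically trivial involution, which excludes even $n$. By [AH] it has no smooth circle action. ∎

### Proof of Corollary C

(1) By Wall [W], closed simply connected smooth 4-manifolds with isomorphic intersection forms become diffeomorphic after adding enough copies of $S^2\times S^2$. Combine this with Rochlin's theorem and the classification of indefinite forms. For some $k$, and up to orientation, $M\#k(S^2\times S^2)$ is then either one of the manifolds in Theorem B or a connected sum of copies of $S^2\times S^2$, $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

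In the first case apply Theorem B. In the second, form equivariant connected sums as above, using the action $[z_0:z_1:\zeta z_2]$ on the projective planes.

(2) Take the product of $m$ copies of $K3\#(S^2\times S^2)$. Each factor has $\hat A=2$. ∎

**Remark 6.1.** By (2), the equivariant Dirac index of $X_n$ at $\zeta=h^2$ is $4/(h+h^{-1})$. Hence
$$\dim(\operatorname{ind}_{\mathbb Z_n}D)^{\mathbb Z_n}=2(-1)^{(n-1)/2}.$$
For $n\equiv1\pmod4$ this is the largest value that Kiyono's inequality (1) allows.

For $n=3$, the three characters have multiplicities $(k_0,k_1,k_2)=(-2,2,2)$. On a homotopy $K3$ surface, Fang's mod $p$ vanishing theorem for Seiberg–Witten invariants [Fa] requires $k_j\le1$ for every $j$, so it does not apply to $X_3$. The nonexistence claim in [Kim] relies on Proposition 4.1 of that preprint, a version of Fang's argument that imposes this bound only on $k_0$. The action on $X_3$ falls in the additional range claimed there.
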